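\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assume}{Assumption}
\newtheorem{algo}{Algorithm}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}

\title{\bf Robustifying Likelihoods Optimally\\ by Re-weighting Predictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Likelihood methods are efficient when the model is right and can fail badly when it is slightly wrong. We show that one modification of Bayes' rule removes this brittleness with the best possible constants, at an arbitrarily small cost in log score. Before each observation, the likelihood is replaced by a nearby one that is least informative. For any data process with densities, dependent or not, the average prediction error is then at most $C$ times the misspecification, plus a term determined by prior mass. This holds simultaneously with $C=2$ in total variation and bounded Wasserstein distance, with $C=\sqrt2$ in Hellinger distance, and with an explicit $C_f$ in bounded $f$-divergences. No estimator improves the constants for total variation, Hellinger distance or smooth $f$-divergences. For independent data we attain the factor 2 with exactly the optimal order of sample size for finite models. We attain both 2 and $\sqrt2$ at rate $\sqrt{d\log n/n}$ for models of pseudo-dimension $d$.
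\end{abstract}

\noindent{\it Keywords:} Coarsened Bayes; Dependent data; Hellinger distance; Minimum distance estimation; Model misspecification; Total variation distance.

\section{Introduction}

A model that is close to the truth can still give a likelihood fit that is far from it. Dewaskar, Tosh, Knoblauch and Dunson (2023) call this \emph{brittleness}. Their optimistically weighted likelihood (OWL) moves the data distribution toward the model, within a total variation (TV) ball of radius $\epsilon$. They relate it to minimum distance estimation and to the coarsened likelihood of Miller and Dunson (2019). Their consistency theorem requires i.i.d.\ data, an adequate choice of $\epsilon$, and the global minimizer of a non-convex objective. For continuous data it also rests on nonparametric estimation of the data density. They leave dependent data and the Wasserstein distance as open directions.

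Behind these issues is a more basic question. Can a single procedure have the best possible guarantee under misspecification, however the misspecification is measured, and lose essentially nothing when the model is right? For a loss $\ell$, such a guarantee has the form
\begin{equation}\label{eq:oracle}
\E\,\ell(P,\hat P)\le C\inf_{\theta}\ell(P,P_\theta)+\delta_n ,
\end{equation}
with $\delta_n\to0$ uniformly over the data distribution $P$. The factor $C$ controls the part of the error that more data cannot remove. Methods based on estimating the density of $P$ can reach $C=1$ for smooth $P$, but not uniformly in $P$.

Previous answers treat one loss at a time. In TV, the estimator of Yatracos (1985) has $C=3$; see Devroye and Lugosi (2001). Bousquet, Kane and Moran (2019) showed that 3 is optimal for estimators that stay inside the model, and that leaving the model allows $C=2$. This matches a lower bound of Chan et al.\ (2014). For finite models, Bousquet et al.\ (2021) reached $C=2$ with a sample size that is optimal up to logarithmic factors.

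In Hellinger distance, $T$-estimators (Birg\'e, 2006) and $\rho$-estimators (Baraud, Birg\'e and Sart, 2017) satisfy \eqref{eq:oracle} with larger constants. To our knowledge the best constant was not known. Baraud and Birg\'e (2020) and Baraud (2024) give Bayesian versions for independent data. Beran (1977) and Lindsay (1994) combine efficiency with robustness asymptotically, in smooth parametric models.

We answer the question affirmatively by exchanging the two roles in OWL. Each candidate model moves toward the current \emph{prediction}, which is known, so no density estimate is needed. The prediction is the posterior average of the moved models, and the posterior is updated by Bayes' rule. The procedure uses each observation once and does not need to know $\epsilon$. Its main properties are these.
\begin{enumerate}
\item Its cumulative log score is never worse than that of ordinary Bayes by more than a prescribed constant. It also satisfies a sequential form of \eqref{eq:oracle}, for dependent data and for countably many losses at once (Theorem~\ref{thm:main}).
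\item The factors are optimal. They are $2$ for TV, $\sqrt2$ for Hellinger distance, and the solution of a one-dimensional extremal problem for any smooth bounded $f$-divergence (Theorem~\ref{thm:lower}).
\item For $M$ candidate densities, $O(\{\log M+\log(1/\alpha)\}/\eta^2)$ observations give factor 2 in TV, with excess error $\eta$ and confidence $1-\alpha$. This closes the gap left by Bousquet et al.\ (2021). For infinite models, finite pseudo-dimension can replace any condition on a prior (Theorems~\ref{thm:finite} and~\ref{thm:vc}).
\end{enumerate}

Several ingredients are borrowed. Moving hypotheses toward each other before forming a likelihood ratio is the idea behind the least favorable pairs of Huber (1965). Our basic inequality is a penalized form of the I-projection inequality of Csisz\'ar (1975), and our inner optimization resembles that of Blahut (1972). Choosing a forecast against which a pool of tests cannot gain is the principle of defensive forecasting (Vovk, Takemura and Shafer, 2005). Averaging sequential predictions to obtain an estimator follows Barron (1987).

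The closest work is that of Kosoy (2017) and Appel and Kosoy (2025), who forecast with hypotheses that are convex sets of distributions. The latter bound the cumulative squared Hellinger distance to a true set by the logarithm of the number of sets. Applied to a grid of TV balls, that bound would already give a version of Theorem~\ref{thm:finite} with an extra logarithm.

Section~\ref{sec:method} defines the procedure and states its guarantee. Section~\ref{sec:iid} gives the consequences for independent data and the lower bounds. Section~\ref{sec:disc} discusses limitations. The proofs are in the Supplement.

\section{Least Informative Likelihoods}\label{sec:method}

\subsection{Setting and losses}

Let $\cX$ be a compact metric space, and give the set $\cP(\cX)$ of probability measures the weak topology. For Euclidean data, add a point at infinity. A \emph{rule} $A=(A_t)_{t\ge1}$ assigns to each history $x_{1:t-1}$ a distribution $A_t\in\cP(\cX)$, in a Borel manner.

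The data follow an unknown rule $P$, so that $P_t$ is the law of $X_t$ given the past. The model is a jointly Borel family of rules $P_\theta$, with a prior $\Pi$ on a Polish space $\Theta$. Regression on given covariates, time series and hidden Markov models all have this form. We make one assumption.

\begin{assume}\label{ass}
All $P_t$ and $P_{\theta,t}$ have densities with respect to a known probability measure $\mu$.
\end{assume}

These densities need not be bounded or smooth. Write $B_t$ for the ordinary Bayes predictive distribution and $b_t$ for its density. We consider three kinds of loss.

\paragraph{Convex metrics.} These are the lower semicontinuous pseudometrics $D\le\TV$ on $\cP(\cX)$ that are convex in each argument. Examples are TV and the Wasserstein distance with ground cost $\min(\|x-y\|,1)$.

\paragraph{Bounded $f$-divergences.} Let $f$ be continuous and convex on $[0,\infty)$, with $0\le f(t)\le|t-1|$. Put $\varphi(p,q)=qf(p/q)$, extended by continuity to $q=0$, and $D_f(P,Q)=\int\varphi(p,q)$.

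\begin{definition}\label{def:Cf}
The constant $C_f\in[0,\infty]$ is the least $C$ such that
\[
\E\,\varphi(\xi,1)\le C\,\E\,\varphi(\xi,u)
\]
for every $u\ge0$ and every finitely valued random variable $\xi\ge0$ with mean one.
\end{definition}

Thus $C_f$ measures how much worse the mean can be than the best one-point summary. For example, let $f(t)=\beta t+1-\beta-t^\beta$ with $0<\beta<1$, and let $a=\E\xi^\beta$. Then $\E\varphi(\xi,1)=1-a$ and $\min_u\E\varphi(\xi,u)=\beta(1-a^{1/\beta})$. Hence $C_f=1/\beta$.

\paragraph{Hellinger distance.} Here $h^2(P,Q)=\frac12\int(\sqrt p-\sqrt q)^2$, which is the case $\beta=1/2$. We treat it separately to obtain a faster rate.

\medskip
For two rules and $\ell=D$ or $\ell=D_f$, define
\[
\ell_n(A,A')=\E\,\frac1n\sum_{t=1}^n\ell(A_t,A'_t),\qquad
h_n(A,A')=\Big(\E\,\frac1n\sum_{t=1}^nh^2(A_t,A'_t)\Big)^{1/2}.
\]
The expectations are under the true rule $P$.

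\subsection{The updating rule}

\begin{definition}
For a convex lower semicontinuous penalty $c:\cP(\cX)\to[0,\infty]$, let
\begin{equation}\label{eq:okl}
I_c(R)=\min_{Q\in\cP(\cX)}\{\KL(Q|R)+c(Q)\}.
\end{equation}
\end{definition}

The optimistic Kullback--Leibler function of Dewaskar et al.\ (2023) is the case where $R=P_\theta$ and $c$ confines $Q$ to a ball around the data distribution. For us, $R$ is the prediction and $c$ keeps $Q$ near a candidate model.

Fix a countable list $\cL$ of losses, positive weights $\omega_\ell$ summing to one, and a number $w\in(0,1)$. We only include $f$-divergences with $C_f<\infty$. Each loss has an associated discrepancy $\kappa_\ell$:
\[
\kappa_D(Q,P')=D(Q,P'),\qquad \kappa_h(Q,P')=\KL\big(P'\,\big|\,(P'+Q)/2\big).
\]
The discrepancy for $D_f$ is constructed in Section~\ref{s:one}. Each $\kappa_\ell$ is jointly lower semicontinuous with values in $[0,1]$. As a function of $Q$, it is convex and 1-Lipschitz in TV.

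We place a prior $\pi_0$ on the following hypotheses $z$. Each has a penalty $c_{z,t}$ at time $t$.
\begin{itemize}
\item The \emph{Bayes} hypothesis has mass $1-w$. Its penalty is zero at $B_t$ and infinite elsewhere.
\item The \emph{reference} hypothesis has mass $w/2$. Its penalty is zero at $\mu$ and infinite elsewhere.
\item The \emph{soft} hypotheses $z=(\theta,\ell,\lambda)$ share mass $w/2$, and $c_{z,t}(Q)=\lambda\kappa_\ell(Q,P_{\theta,t})$. The coordinates are independent, with $\theta\sim\Pi$, $\ell\sim\omega$, and $\lambda=2^{-j}$ with probability $1/\{(j+1)(j+2)\}$ for $j\ge0$.
\end{itemize}

\begin{algo}[Least informative updating]\label{alg}
For $t=1,2,\ldots$:
\begin{enumerate}
\item Predict with a minimizer $R_t$ of $F_t(R)=\int I_{c_{z,t}}(R)\,\pi_{t-1}(dz)$.
\item Let $Q_{z,t}$ attain $I_{c_{z,t}}(R_t)$, and put $v_{z,t}=dQ_{z,t}/dR_t$.
\item Observe $X_t$ and set $\pi_t(dz)=v_{z,t}(X_t)\,\pi_{t-1}(dz)$.
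\end{enumerate}
The Bayes hypothesis is dropped if its weight becomes zero.
\end{algo}

\begin{proposition}\label{prop}
The minimizers exist and can be chosen measurably. They satisfy $\mu\ll R_t$ and
\begin{equation}\label{eq:fixed}
R_t=\int Q_{z,t}\,\pi_{t-1}(dz).
\end{equation}
In particular, each $\pi_t$ is almost surely a probability measure.
\end{proposition}

By \eqref{eq:fixed}, step 3 is exactly Bayes' rule for the likelihood $Q_{z,t}$. This likelihood minimizes the mutual information between $z$ and $X_t$, plus the average penalty. The objective $F_t$ is convex. With infinite penalties for leaving the model, the procedure would be ordinary Bayesian updating.

\subsection{Efficiency and robustness}

For $\ell\in\cL$ and $\epsilon\ge0$, define the adequate parameters and the remainder by
\[
\Theta_\epsilon=\{\theta:\ell_n(P,P_\theta)\le\epsilon\},\qquad
\delta^2=\frac1n\Big\{\log\frac{2}{w\,\omega_\ell\,\Pi(\Theta_\epsilon)}+2\log(2+\log_2n)\Big\}.
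\]
Let $r_t$ be the $\mu$-density of the absolutely continuous part of $R_t$.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, Algorithm~\ref{alg} has the following properties for every $P$, every $n$, every $\epsilon\ge0$ and every loss in $\cL$.
\begin{enumerate}
\item[(i)] Almost surely, $\prod_{t\le n}r_t(X_t)\ge(1-w)\prod_{t\le n}b_t(X_t)$.
\item[(ii)] For a convex metric, $D_n(P,R)\le2\epsilon+2\delta$. Moreover, any measurable minimizer $\hat\theta$ of $\sum_{t\le n}D(P_{\theta,t},R_t)$ satisfies $\E\,n^{-1}\sum_{t\le n}D(P_t,P_{\hat\theta,t})\le3\epsilon+4\delta$.
\item[(iii)] For a bounded $f$-divergence, $(D_f)_n(P,R)\le C_f\,\epsilon+10\delta$.
\item[(iv)] For the Hellinger distance, $h_n(P,R)\le\sqrt2\,\epsilon+2\delta$.
\end{enumerate}
\end{theorem}

By (i), the cumulative Kullback--Leibler risk exceeds that of Bayes by at most $\log\{1/(1-w)\}$, for all $n$. For comparison, the risk of Bayes itself grows like $(k/2)\log n$ in a correct regular model with $k$ parameters (Clarke and Barron, 1990).

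Parts (ii)--(iv) need prior mass only in the loss of interest. They have no Kullback--Leibler support condition, no entropy condition and no mixing condition. For example, let $\Pi$ be uniform on the unit ball of $\mathbb R^k$. Suppose that $D(P_{\theta,t},P_{\theta',t})\le L\|\theta-\theta'\|$ for all histories, with $L\ge1$. For fixed $w$ and $\omega$, part (ii) gives
\[
D_n(P,R)\le2\inf_\theta D_n(P,P_\theta)+O\big(\sqrt{k\log(2Ln)/n}\big).
\]

\section{Optimal estimation from independent data}\label{sec:iid}

In this section the observations are i.i.d.\ from $P\ll\mu$, and each $P_\theta$ is a single distribution with density $p_\theta$. By convexity, the average $\bar R=n^{-1}\sum_{t\le n}R_t$ inherits the bounds on $R$ in (ii)--(iv).

\subsection{Finite models}

\begin{theorem}\label{thm:finite}
Let $|\Theta|=M$ and let $D$ be a convex metric. There is an estimator $\hat P$ such that, for every $P$ and $\alpha\in(0,1)$, with probability at least $1-\alpha$,
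\[
D(P,\hat P)\le2\min_\theta D(P,P_\theta)+\sqrt{\frac{\log(M+1)}{2n}}+\sqrt{\frac{\log(1/\alpha)}{2n}}.
\]
\end{theorem}

For TV, the usual Fano and two-point arguments show that both remainder terms are needed in the worst case, up to constants, even if the model is correct.

\subsection{Infinite models}

The \emph{pseudo-dimension} of a model is the Vapnik--Chervonenkis (VC) dimension of the sets $\{(x,y):y<p_\theta(x)\}$. We take $\Theta$ countable to avoid measurability questions. A TV-dense countable submodel has the same approximation errors as the full model.

\begin{theorem}\label{thm:vc}
For a model of pseudo-dimension $d\ge1$ and for $n\ge2$, there is a randomized estimator $\hat P$ such that, for every $P$,
\begin{align*}
\E\,\TV(P,\hat P)&\le2\inf_\theta\TV(P,P_\theta)+C\sqrt{d\log n/n},\\
\big(\E\,h^2(P,\hat P)\big)^{1/2}&\le\sqrt2\,\inf_\theta h(P,P_\theta)+C\sqrt{d\log n/n}.
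\end{align*}
Here $C$ is an absolute constant. If the Yatracos sets $\{p_\theta>p_{\theta'}\}$ have VC dimension $V\ge1$, then $d\le13V$.
\end{theorem}

The model need not be compact, and its likelihood may be unbounded. The last sentence shows that the theorem covers every model to which the classical VC bound with factor 3 applies.

\subsection{The constants cannot be improved}

\begin{theorem}\label{thm:lower}
Suppose that either $\ell=\TV$ and $C<2$, or $\ell=D_f$ and $C<C_f$, where $f$ is differentiable at $1$ and positive elsewhere. Then there are a finite model on $[0,1]$ and a number $\gamma>0$ with the following property. For every $n$ and every estimator $\hat P$, some $P$ with a Lebesgue density satisfies
\[
\E\,\ell(P,\hat P)\ge C\min_\theta\ell(P,P_\theta)+\gamma .
\]
\end{theorem}

The TV case is due to Chan et al.\ (2014). Since $C_f=2$ for $h^2$, the factor $\sqrt2$ in Theorems~\ref{thm:main} and~\ref{thm:vc} is optimal.

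Leaving the model is also necessary for robustness in two losses at once. Let
\begin{gather*}
P=\mathrm{Ber}(0)\otimes\mathrm{Ber}(\tfrac12+\eta),\\
P_{\theta_1}=\mathrm{Ber}(0)\otimes\mathrm{Ber}(\tfrac12),\qquad
P_{\theta_2}=\mathrm{Ber}(\eta^{3/2})\otimes\mathrm{Ber}(\tfrac12+\eta).
\end{gather*}
The TV distances from $P$ are $\eta$ and $\eta^{3/2}$, while the Hellinger distances have orders $\eta$ and $\eta^{3/4}$. As $\eta\to0$, either choice of parameter loses an unbounded factor in one of the two losses. So no weighted maximum likelihood estimator can satisfy both inequalities of Theorem~\ref{thm:vc}, even with larger constants.

\section{Discussion}\label{sec:disc}

For prediction and density estimation, there is no need to choose between the log score of Bayes and optimal robustness. There is also no need to decide in advance on one distance or one radius.

Some questions remain. We make no claim about running time: the inner problem is convex, but it involves integrals over $\Theta$ and $\cX$. Our bounds concern time-averaged predictions and the estimator $\hat\theta$, and we have not studied the coverage of credible sets from $\pi_n$. Misspecification is measured through laws conditional on the observed past, which does not capture an adversary who sees future data. Finally, we do not know whether the logarithm in the TV bound of Theorem~\ref{thm:vc} is necessary.

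\newpage
\begin{center}\textbf{\large Supplementary Materials}\end{center}
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Properties of the update}

For a convex penalty $c$, write
\[
c'(Q;P)=\lim_{s\downarrow0}\frac{c((1-s)Q+sP)-c(Q)}{s}\le c(P)-c(Q).
\]

\begin{lemma}\label{lem:proj}
Let $c$ be finite, convex and $\lambda$-Lipschitz in TV. Let $Q$ attain $I_c(R)$, and put $v=dQ/dR$. Then, $R$-almost everywhere, $\log v$ lies in an interval of length $\lambda$ containing $0$. For every $P\ll R$,
\begin{equation}\label{eq:proj}
\int\log v\,dP\ge\KL(Q|R)-c'(Q;P).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $0<a<b$, and that $A=\{v<a\}$ and $B=\{v>b\}$ both have positive $R$-measure. For small $s>0$, replace $Q$ by the probability measure $Q+s\{R(\cdot|A)-R(\cdot|B)\}$. By convexity of $x\log x$, the objective in \eqref{eq:okl} increases by at most
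\[
s\big\{\log(a+s/R(A))-\log(b-s/R(B))+\lambda\big\}.
\]
This must be non-negative, so $\log(b/a)\le\lambda$. Since $\int v\,dR=1$, the first claim follows.

If $dP/dR$ is bounded, the derivative of $\KL((1-s)Q+sP|R)$ at $s=0$ is $\int\log v\,dP-\KL(Q|R)$. Minimality then gives \eqref{eq:proj}. Both sides of \eqref{eq:proj} are $\lambda$-Lipschitz in $P$ for the TV distance, so it extends to all $P\ll R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Assume inductively that $\pi_{t-1}$ is a probability measure, Borel in the history, with positive weight on the reference hypothesis.

The space $\cP(\cX)$ is compact, and $\KL$ is jointly convex and lower semicontinuous. Hence the minimum in \eqref{eq:okl} is attained, and $I_c$ is convex and lower semicontinuous. By Fatou's lemma, so is $F_t$. It is finite at $(B_t+\mu)/2$, so it has a minimizer $R_t$ with finite value.

Let $R'=\int Q_{z,t}\,\pi_{t-1}(dz)$. The chain rule gives
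\[
\int\KL(Q_{z,t}|R_t)\,\pi_{t-1}(dz)=\int\KL(Q_{z,t}|R')\,\pi_{t-1}(dz)+\KL(R'|R_t).
\]
Thus $F_t(R')\le F_t(R_t)-\KL(R'|R_t)$, which forces $R'=R_t$. This is \eqref{eq:fixed}. One component of the mixture is $\mu$, so $\mu\ll R_t$.

For measurability we use the following consequence of Corollary 1 of Brown and Purves (1973). A Borel function on the product of a Polish space and a compact metric space, lower semicontinuous in the second variable, has a Borel selection of minimizers in that variable. Apply it first to $Q$, and then to $R$. Choose a jointly measurable version of the densities $v_{z,t}$. By Lemma~\ref{lem:proj}, we may require $|\log v_{z,t}|\le\lambda$ everywhere for soft hypotheses.

By \eqref{eq:fixed}, $\int v_{z,t}(x)\,\pi_{t-1}(dz)=1$ for $\mu$-almost every $x$. The reference hypothesis has $v_{z,t}(x)>0$ for $\mu$-almost every $x$. On the exceptional set, which has probability zero by Assumption~\ref{ass}, put $\pi_t=\pi_{t-1}$. This completes the induction.
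\end{proof}

\section{One-step inequalities}\label{s:one}

We show that a soft hypothesis gains log weight, in expectation, whenever the prediction violates its guarantee by a margin. First we construct the discrepancy for an $f$-divergence.

\begin{lemma}\label{lem:psi}
If $C_f<\infty$, there is a non-decreasing $\psi:[0,\infty)\to[-1,1]$ such that, for all $p,u\ge0$ and $q>0$,
\begin{equation}\label{eq:psi}
\varphi(p,q)\le C_f\,\varphi(p,u)+(p-q)\,\psi(u/q).
\end{equation}
The same holds with $\psi$ replaced by either of its one-sided limits.
\end{lemma}

\begin{proof}
By homogeneity take $q=1$. The case $p=1$ is trivial. For $p\ne1$ put
\[
a(p,u)=\frac{\varphi(p,1)-C_f\varphi(p,u)}{p-1},\qquad
L(u)=\sup_{p>1}a(p,u),\qquad U(u)=\inf_{p<1}a(p,u).
\]
Inequality \eqref{eq:psi} says that $L\le\psi\le U$. Definition~\ref{def:Cf}, applied to two-valued $\xi$, gives $L(u)\le U(u)$. Since $\varphi(p,1)\le|p-1|$, we have $L\le1$ and $U\ge-1$.

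The function $\varphi(p,\cdot)$ is non-increasing on $[0,p]$ and non-decreasing on $[p,\infty)$. Hence $L$ is non-decreasing on $[0,1]$ and $U$ is non-decreasing on $[1,\infty)$. Given $u\le u'$, let $m$ be the point of $[u,u']$ nearest to $1$. Then $L(u)\le L(m)\le U(m)\le U(u')$. We can therefore take
\[
\psi(u')=\max\Big\{-1,\ \sup_{u\le u'}L(u)\Big\}.
\]
The last claim follows from the continuity of $\varphi$.
\end{proof}

The function $g(t)=-\int_1^t\psi(1/s)\,ds$ is convex and 1-Lipschitz, with $g(1)=0$. Define
\[
\kappa_{D_f}(Q,P')=\frac12\int p'\,g(q/p'),
\]
where the integrand is $-q\psi(0+)$ when $p'=0$. This is itself an $f$-divergence, so it is non-negative, convex and lower semicontinuous. The integrand is 1-Lipschitz in $q$, so $\kappa_{D_f}$ is 1-Lipschitz in TV. The same holds for $\kappa_h$, whose integrand has $q$-derivative $-p'/(p'+q)\in[-1,0]$.

\begin{lemma}\label{lem:step}
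Let $P,P'\ll R$. Let $Q$ attain $I_c(R)$ for $c=\lambda\kappa_\ell(\cdot,P')$, and put $v=dQ/dR$. For the three kinds of loss, respectively,
\begin{align}
\int\log v\,dP&\ge\lambda\{D(P',R)-D(P,P')\}-\lambda^2/8,\label{eq:a}\\
\int\log v\,dP&\ge\frac\lambda2\{D_f(P,R)-C_fD_f(P,P')-4\lambda\}\qquad(\lambda\le1),\label{eq:b}\\
\int\log v\,dP&\ge\frac{2\lambda}{2+\lambda}\,h^2(P,R)-2\lambda\,h^2(P,P').\label{eq:c}
\end{align}
\end{lemma}

\begin{proof}
\emph{Convex metrics.} Put $s=\TV(Q,R)$. By \eqref{eq:proj}, Pinsker's inequality and the triangle inequality,
\[
\int\log v\,dP\ge2s^2+c(Q)-c(P)\ge2s^2-\lambda s+\lambda\{D(P',R)-D(P,P')\}.
\]
Now use $2s^2-\lambda s\ge-\lambda^2/8$.

In the other two cases, let $p$, $u$ and $q=v>0$ be the $R$-densities of $P$, $P'$ and $Q$. The integrands defining the penalties are Lipschitz in $q$, so we may differentiate under the integral.

\emph{Bounded $f$-divergences.} We have $-c'(Q;P)=\frac\lambda2\int(p-q)\tilde\psi(u/q)\,dR$, where at each point $\tilde\psi$ is a one-sided limit of $\psi$. By \eqref{eq:proj} and \eqref{eq:psi},
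\[
\int\log v\,dP\ge\frac\lambda2\{D_f(P,Q)-C_fD_f(P,P')\}.
\]
The convex function $\varphi(p,\cdot)$ satisfies $0\le\varphi(p,r)\le|p-r|$, so its subgradients at $r=1$ lie in $[-p,1]$. Also $|q-1|\le\exp(\lambda)-1\le2\lambda$. Hence $\varphi(p,1)\le\varphi(p,q)+2\lambda(1+p)$. Integration gives $D_f(P,R)\le D_f(P,Q)+4\lambda$, and \eqref{eq:b} follows.

\emph{Hellinger distance.} Since $\int(p-q)\,dR=0$,
\[
-c'(Q;P)=\lambda\int(p-q)\frac{u}{u+q}\,dR=\frac\lambda2\int(p-q)\frac{u-q}{u+q}\,dR.
\]
The ratio $(u-q)/(u+q)$ is also the statistic in the robust test of Suresh (2021). Expanding both sides verifies the identity
\begin{multline*}
2(\sqrt p-\sqrt u)^2+(p-q)\frac{u-q}{u+q}-(\sqrt p-\sqrt q)^2\\
=\frac{2u(\sqrt p-\sqrt u)^2+2\sqrt{pq}\,(\sqrt q-\sqrt u)^2}{u+q}\ \ge\ 0.
\end{multline*}
Therefore $-c'(Q;P)\ge\lambda\{h^2(P,Q)-2h^2(P,P')\}$. Insert this and $\KL(Q|R)\ge2h^2(Q,R)$ into \eqref{eq:proj}. Finally, the Cauchy--Schwarz and triangle inequalities give
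\[
2h^2(Q,R)+\lambda h^2(P,Q)\ge\frac{2\lambda}{2+\lambda}h^2(P,R).\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:finite}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The weight of the Bayes hypothesis at time $n$ is $(1-w)\prod_{t\le n}b_t(X_t)/r_t(X_t)$. It is at most one, which proves (i).

For the other parts we may assume $\delta<1$, since $D\le1$, $h\le1$ and $D_f\le2$. Note that $\delta\ge n^{-1/2}$. Fix $\lambda=2^{-j}\ge\delta$, so that $j\le\log_2n$. The set $A=\Theta_\epsilon\times\{\ell\}\times\{\lambda\}$ then satisfies $\log\{1/\pi_0(A)\}\le n\delta^2$.

Let $\rho=\Pi(\cdot\,|\,\Theta_\epsilon)$, and abbreviate $v_{(\theta,\ell,\lambda),t}$ to $v_{\theta,t}$. By Jensen's inequality, almost surely
\[
\int\sum_{t\le n}\log v_{\theta,t}(X_t)\,\rho(d\theta)\le\log\frac{\pi_n(A)}{\pi_0(A)}\le n\delta^2 .
\]
The summands are bounded, and the function $v_{\theta,t}$ is determined by $X_{1:t-1}$. Taking expectations gives
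\begin{equation}\label{eq:budget}
\int\Big(\E\,\frac1n\sum_{t\le n}\int\log v_{\theta,t}\,dP_t\Big)\rho(d\theta)\le\delta^2 .
\end{equation}
Since $P_t,P_{\theta,t}\ll\mu\ll R_t$, Lemma~\ref{lem:step} applies to each term.

For (ii) and (iii), choose $\lambda\in[\delta,2\delta)$. From \eqref{eq:a} and \eqref{eq:budget},
\begin{equation}\label{eq:near}
\int D_n(P_\theta,R)\,\rho(d\theta)\le\epsilon+\delta^2/\lambda+\lambda/8\le\epsilon+2\delta .
\end{equation}
The triangle inequality gives $D_n(P,R)\le2\epsilon+2\delta$. The criterion minimized by $\hat\theta$ is at most its $\rho$-average. So \eqref{eq:near} also bounds $\E\,n^{-1}\sum_tD(P_{\hat\theta,t},R_t)$, and a second triangle inequality completes (ii).

From \eqref{eq:b} and \eqref{eq:budget},
\[
(D_f)_n(P,R)\le C_f\epsilon+2\delta^2/\lambda+4\lambda\le C_f\epsilon+10\delta,
\]
which is (iii).

For (iv) we may assume $\epsilon\le1$. From \eqref{eq:c} and \eqref{eq:budget},
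\[
h_n^2(P,R)\le(1+\lambda/2)(2\epsilon^2+\delta^2/\lambda)=2\epsilon^2+\lambda\epsilon^2+\delta^2/\lambda+\delta^2/2 .
\]
Take $\lambda=1$ if $\epsilon\le\delta$, and $\lambda\in[\delta/\epsilon,2\delta/\epsilon)$ otherwise. In both cases the right side is at most $2\epsilon^2+3\epsilon\delta+\frac32\delta^2\le(\sqrt2\epsilon+2\delta)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $\lambda=\sqrt{8\log(M+1)/n}$. Run Algorithm~\ref{alg} with equal prior weights on the reference hypothesis and the $M$ hypotheses $(\theta,D,\lambda)$, and let $\hat P=\bar R$. The proof of Proposition~\ref{prop} is unchanged.

Fix $\theta$ minimizing $D(P,P_\theta)$. Its final weight is at most one, so $\sum_t\log v_{\theta,t}(X_t)\le\log(M+1)$. Given the past, each summand lies in an interval of length $\lambda$, by Lemma~\ref{lem:proj}. The Azuma--Hoeffding inequality therefore gives, with probability at least $1-\alpha$,
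\[
\sum_{t\le n}\int\log v_{\theta,t}\,dP\le\log(M+1)+\lambda\sqrt{n\log(1/\alpha)/2}.
\]
By \eqref{eq:a} and convexity,
\[
D(P_\theta,\bar R)\le D(P,P_\theta)+\frac{\log(M+1)}{\lambda n}+\frac\lambda8+\sqrt{\frac{\log(1/\alpha)}{2n}} .
\]
Substitute $\lambda$ and apply the triangle inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:vc}}

We use two thirds of the sample to build a short list of parameters that contains an almost optimal one. We then run Algorithm~\ref{alg} on that list. Below, $C$ denotes absolute constants. We may assume that $n/(d\log n)$ exceeds a large absolute constant, since the bounds are otherwise trivial.

We use three standard facts about a countable class of sets of VC dimension at most $d$ and $N$ i.i.d.\ points (Devroye and Lugosi, 2001; Blumer et al., 1989). There is an absolute constant $C_0\ge1$ such that:
\begin{enumerate}
\item[(V1)] The expected largest difference between empirical and true probabilities is at most $C_0\sqrt{d/N}$.
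\item[(V2)] The expected largest probability of a set containing no sample point is at most $C_0d\log(2N)/N$.
\item[(V3)] The class has at most $(N+1)^d$ traces on any $N$ points, and at most $(eN/d)^d$ if $N\ge d$.
\end{enumerate}
For any fixed function $y$, the sets $\{x:p_\theta(x)>y(x)\}$ have VC dimension at most $d$, and so do their complements.

\subsection{A lottery that competes with every parameter}

The next lemma adapts the maximal lotteries of voting theory (Fishburn, 1984). Given points $x_1,\ldots,x_N$, call an index set $B$ \emph{unbounded} if it is empty or if $\sup_\theta\min_{i\in B}p_\theta(x_i)=\infty$.

\begin{lemma}\label{lem:lottery}
Given $x_1,\ldots,x_N$, there is a finitely valued random parameter $\theta'$ with the following property. For every $\theta$ with $p_\theta(x_i)>0$ for all $i$, there is an unbounded set $B$ such that
\[
\E\,\#\{i:2p_{\theta'}(x_i)>p_\theta(x_i)\}\ge N/2-|B|.
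\]
\end{lemma}

\begin{proof}
Choose $\tau>0$ larger than every finite value of $\sup_\theta\min_{i\in B}p_\theta(x_i)$, as $B$ ranges over non-empty index sets. Then $B_\theta=\{i:p_\theta(x_i)>\tau\}$ is unbounded for every $\theta$.

Put $k_i(\theta)=\lfloor\log_2\min(p_\theta(x_i),\tau)\rfloor$, allowing the value $-\infty$. These values are bounded above, so they are well ordered by $\ge$. By Dickson's lemma for finite products of well orders, there is a finite $F\subseteq\Theta$ such that every vector $k(\theta)$ is coordinatewise at most some $k(\tilde\theta)$ with $\tilde\theta\in F$.

The zero-sum game on $F$ with payoff $\sum_i\mathrm{sign}\{k_i(\theta')-k_i(\theta)\}$ is symmetric, so its value is zero. Let $\theta'$ follow an optimal strategy. Its expected payoff is non-negative against every element of $F$, and hence against every $\theta\in\Theta$. Thus $\E\,\#\{i:k_i(\theta')\ge k_i(\theta)\}\ge N/2$. For $i\notin B_\theta$, the inequality $k_i(\theta')\ge k_i(\theta)$ implies $2p_{\theta'}(x_i)>p_\theta(x_i)$.
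\end{proof}

\subsection{Building the list}

Fix $\theta^*\in\Theta$ and write $p_*=p_{\theta^*}$. Let $\nu$ be the measure with density $\min(p,p_*)$, and put
\[
\Delta(\theta)=\int(1-p_\theta/p_*)_+\,d\nu .
\]

\begin{lemma}\label{lem:list}
From at most $2n/3$ observations, and without knowing $P$ or $\theta^*$, one can construct a random list $\Lambda\subseteq\Theta$ such that
\[
|\Lambda|\le(n^3+1)^d\qquad\text{and}\qquad\E\min_{\theta\in\Lambda}\Delta(\theta)\le Cd\log n/n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an envelope.} Take $T=\lceil8\log n\rceil$ blocks of $b=\lfloor n/(3T)\rfloor$ observations. For each non-empty subset $S$ of each block, draw $\theta_S$ from the lottery of Lemma~\ref{lem:lottery} for $S$. Put $G=2\sum_Sp_{\theta_S}$. Then $\int G\,d\mu\le2^{n+1}$. We claim that
\begin{equation}\label{eq:env}
\E\,\nu(p_*>G)\le Cd\log n/n .
\end{equation}

For the analysis only, mark each observation $X$ independently with probability $(d\nu/dP)(X)$. Let $U_0=\{p_*>0\}$. Let $S_j$ consist of the marked observations of block $j$ that lie in $U_{j-1}$. Put
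\[
U_j=U_{j-1}\cap\{2p_{\theta_{S_j}}\le p_*\},
\]
with $U_j=U_{j-1}$ if $S_j$ is empty. Then $\{p_*>G\}\subseteq U_T$.

Condition on $U_{j-1}$, and suppose that $m=\nu(U_{j-1})>0$. The size $N=|S_j|$ is binomial with parameters $b$ and $m$. Given $N\ge1$, the points of $S_j$ are i.i.d.\ from $\tilde\nu=\nu(\cdot\,\cap U_{j-1})/m$.

For every $L>0$, each unbounded subset of $S_j$ lies in a set $\{p_\theta>Lp_*\}$. Such a set has $\tilde\nu$-measure at most $1/(Lm)$. Apply (V1) and let $L\to\infty$. This shows that the largest unbounded subset has expected size at most $NC_0\sqrt{d/N}$. Lemma~\ref{lem:lottery} and a second use of (V1) now give
\[
\E\big[\tilde\nu(2p_{\theta_{S_j}}>p_*)\,\big|\,U_{j-1},N\big]\ge\tfrac12-2C_0\sqrt{d/N}.
\]

The right side is at least $1/4$ when $N\ge N_0=\lceil64C_0^2d\rceil$. If $bm\ge N_0$, this event has probability at least $1/2$, because a binomial median is at least the integer part of the mean. So in all cases
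\[
\E[\nu(U_j)\,|\,U_{j-1}]\le\tfrac78\,\nu(U_{j-1})+N_0/b .
\]
Hence $\E\,\nu(U_T)\le(7/8)^T+8N_0/b$, which proves \eqref{eq:env}.

\emph{Step 2: quantization.} Put $y_j=(1-1/n)^jG$ for $1\le j\le J=3n^2$. Then $\int y_J\,d\mu\le1/n$. Take $\lfloor n/3\rfloor$ fresh observations $X_i$, and classify the parameters by the bits $1\{p_\theta(X_i)>y_j(X_i)\}$. By (V3) there are at most $(n^3+1)^d$ classes. Let $\Lambda$ contain the first member of each class, in a fixed enumeration of $\Theta$.

Let $y(x)$ be the largest $y_j(x)$ strictly below $p_*(x)$, or $-1$ if there is none. This function does not depend on the fresh observations. The representative $\theta'$ of the class of $\theta^*$ has $p_{\theta'}(X_i)>y(X_i)$ for every $i$. So (V2) gives $\E\,P(p_{\theta'}\le y)\le Cd\log n/n$.

Where $y_J<p_*\le G$, we have $y\ge(1-1/n)p_*$. Also $\nu(p_*\le y_J)\le1/n$. Therefore
\[
\Delta(\theta')\le\nu(p_*>G)+P(p_{\theta'}\le y)+2/n,
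\]
and the lemma follows from \eqref{eq:env}.
\end{proof}

\subsection{Completing the proof}

Let $s=(1-p_\theta/p_*)_+$, with $s=0$ where $p_*=0$. Since $\min(p,p_\theta)\ge(1-s)\min(p,p_*)$,
\begin{equation}\label{eq:tvlist}
\TV(P,P_\theta)\le\TV(P,P_{\theta^*})+\Delta(\theta).
\end{equation}
For the Hellinger distance, use $\sqrt{p_\theta}\ge(1-s)\sqrt{p_*}$ and
\[
\sqrt{pp_*}=\min(p,p_*)+\sqrt{\min(p,p_*)}\;|\sqrt p-\sqrt{p_*}|.
\]
With $h_*=h(P,P_{\theta^*})$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hlist}
h^2(P,P_\theta)\le h_*^2+\int s\sqrt{pp_*}\,d\mu\le h_*^2+\Delta(\theta)+h_*\sqrt{2\Delta(\theta)}\le\big(h_*+\sqrt{\Delta(\theta)}\big)^2 .
\end{equation}

Run Algorithm~\ref{alg} on the remaining observations, with $\Pi$ uniform on $\Lambda$, $w=1/2$, and equal weights on TV and $h$. Let $\hat P$ be the average prediction. Conditionally on $\Lambda$, apply Theorem~\ref{thm:main} with $\epsilon$ equal to the smallest loss on the list. Its remainder satisfies $\delta^2\le Cd\log n/n$. Now use \eqref{eq:tvlist}, \eqref{eq:hlist}, Lemma~\ref{lem:list} and Minkowski's inequality. As $\theta^*$ was arbitrary, both risk bounds follow.

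It remains to compare $d$ with $V$. Take $d$ shattered pairs $(x_i,y_i)$. For each $a\in\{0,1\}^d$, choose $\theta_a$ such that $p_{\theta_a}(x_i)>y_i$ exactly when $a_i=1$. The set $\{p_{\theta_a}>p_{\theta_{a'}}\}$ contains $x_i$ if $(a_i,a_i')=(1,0)$, and excludes it if $(a_i,a_i')=(0,1)$. So each trace arises from at most $3^d$ of the $4^d$ pairs $(a,a')$. If $d\ge V$, then (V3) gives $(4/3)^d\le(ed/V)^V$, which forces $d\le13V$. \qed

\section{Proof of Theorem~\ref{thm:lower}}

Split $[0,1]$ into equal intervals $A_1,\ldots,A_k$, and each of these into $N$ equal blocks. Let $\xi\ge0$ be finitely valued with mean one. To \emph{fill} a block with $\xi$, take a step function on the block whose values are distributed as $\xi$, and apply a uniformly random cyclic shift. Shifts in different blocks are independent.

We will draw $J$ uniformly from $\{1,\ldots,k\}$, and obtain the density $p$ by filling the blocks in a way that depends on $J$. Every block then has probability $1/(kN)$. So, with probability at least $1-n^2/N$, no two observations share a block.

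On this event, the likelihood averaged over the shifts equals one for every $J$. Given the data, $J$ is therefore still uniform, and the shifts of the unvisited blocks are uniform and independent of $J$. The unvisited blocks have total length at least $1-n/N$. Suppose that
\[
\inf_{r\ge0}\E\,\varphi(p(x),r)\ge\Gamma\qquad\text{for almost every }x,
\]
where the expectation is over $J$ and the shifts. Apply this with $r$ equal to the density at $x$ of the absolutely continuous part of $\hat P$. For every estimator we obtain
\begin{equation}\label{eq:low}
\E\,D_f(P,\hat P)\ge(1-n^2/N)(1-n/N)\,\Gamma\qquad(N\ge n^2).
\end{equation}

In the constructions below, the model and the number $\epsilon=D_f(P,P_{\theta_J})$ do not depend on $N$, $J$ or the shifts. It thus suffices to arrange that $\Gamma>C\epsilon$, where we may assume $C\ge0$. For large $N$, some realization of $P$ then satisfies the theorem with $\gamma=(\Gamma-C\epsilon)/2$.

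\emph{Smooth $f$-divergences.} Choose $\xi$ and $u$ with $\E\varphi(\xi,1)>C\,\E\varphi(\xi,u)$, and let $k>\max(u,1)$. Give $P_{\theta_j}$ density $u$ on $A_j$ and $(k-u)/(k-1)$ elsewhere. Fill the blocks of $A_J$ with $\xi$, and put $p=1$ elsewhere. Since $f'(1)=0$, as $k\to\infty$ we have
\[
k\epsilon=\E\varphi(\xi,u)+(k-1)\,\varphi\Big(1,\frac{k-u}{k-1}\Big)\longrightarrow\E\varphi(\xi,u).
\]
We can take
\[
k\Gamma=\inf_{r\ge0}\big\{(k-1)\varphi(1,r)+\E\varphi(\xi,r)\big\}\longrightarrow\E\varphi(\xi,1).
\]
The limit holds because the convex function $\varphi(1,\cdot)$ vanishes only at $1$, so approximate minimizers tend to $1$. Thus $\Gamma>C\epsilon$ for large $k$.

\emph{Total variation.} Here $\varphi(p,r)=|p-r|/2$. Take $k=2$ and a small $\eta>0$. Give $P_{\theta_j}$ density $1+\eta$ on $A_j$ and $1-\eta$ elsewhere. Fill $A_J$ with $\xi_1$, which equals $0$ with probability $\eta/(1+\eta)$ and $1+\eta$ otherwise. Fill the other half with $\xi_2$, which equals $2-\eta$ with probability $\eta$ and $1-\eta$ otherwise. Then $\epsilon=\eta/2$. For independent copies of $\xi_1$ and $\xi_2$ and every $r$,
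\[
\E\,\varphi(p(x),r)=\tfrac14\big(\E|\xi_1-r|+\E|\xi_2-r|\big)\ge\tfrac14\E|\xi_1-\xi_2|=\eta-O(\eta^2).
\]
This exceeds $C\epsilon$ for any fixed $C<2$ once $\eta$ is small. \qed

\end{document}
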